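\documentclass[a4paper,11pt,oneside,reqno]{amsart}
\usepackage{amsmath,amssymb,mathtools}
\usepackage[margin=2.8cm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\cU}{\mathcal U}
\newcommand{\sA}{\mathsf A}
\newcommand{\sB}{\mathsf B}
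\newcommand{\sD}{\mathsf D}
\newcommand{\sR}{\mathsf R}
\newcommand{\sd}{\mathsf d}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\eps}{\varepsilon}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\dv}{div}

\title[Weak error expansion with singular interaction]{Weak error expansion of McKean-Vlasov particle systems with critically singular interaction}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For McKean-Vlasov equations with smooth coefficients, the weak error has an expansion in powers of the time-step \cite{TT,JL} and in powers of the inverse of the number $N$ of particles \cite{CST}. We obtain such expansions for interaction kernels with a singularity of order $1/|x|$ in dimension $d\ge2$. This class contains the Biot-Savart kernel of the two-dimensional Navier-Stokes equation and the attractive Keller-Segel kernel. No smallness, sign or symmetry condition is imposed, and the results hold for as long as the limiting density stays bounded. For the particle system without any cutoff, the weak error has an expansion to every order in $1/N$. In particular, chaos propagates at the rate $1/N$, and the $k$-particle cumulants are of order $N^{1-k}$. For the Euler-Maruyama scheme with Gaussian blobs, the expansion in $1/N$ is uniform over time-steps larger than any given power of $1/N$, and its leading term has a Talay-Tubaro expansion when the initial density is smooth.
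\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{sec:intro}

Let $d\ge2$ and $T\in(0,\infty)$. On a filtered probability space, let $B,B^1,B^2,\ldots$ be independent $d$-dimensional Brownian motions. Given a kernel $K\colon\R^d\to\R^d$ and a probability density $\rho_0$, we consider the McKean-Vlasov SDE
\begin{equation}\label{eq:mv}
Y_t=Y_0+\int_0^tK*\rho_s(Y_s)\dd s+B_t,\qquad\rho_s\text{ is the density of }Y_s,
\end{equation}
and the particle system $X^N=(X^{N,1},\ldots,X^{N,N})$ given by
\begin{equation}\label{eq:ps}
X^{N,i}_t=X^i_0+\frac1N\sum_{j\ne i}\int_0^tK(X^{N,i}_s-X^{N,j}_s)\dd s+B^i_t .
\end{equation}
The initial positions $X^i_0$ are $\cF_0$-measurable and i.i.d. with density $\rho_0$. A \emph{weak solution} of \eqref{eq:ps} is a continuous adapted process, on some such space, for which the integrals converge absolutely and the equalities hold almost surely.

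The kernels of interest here blow up like $1/|x|$, so that the drift has the same scaling as the noise. The main examples are, for $d=2$ and $\gamma\in\R$,
\begin{equation}\label{eq:examples}
K(x)=\gamma\frac{x^\perp}{|x|^2}\qquad\text{and}\qquad K(x)=-\gamma\frac{x}{|x|^2}.
\end{equation}
With the first one, $\rho$ solves the Navier-Stokes equation in vorticity form, and \eqref{eq:ps} is the stochastic vortex model. The second one gives the Keller-Segel equation when $\gamma>0$ and the Coulomb gas when $\gamma<0$. Since $\gamma$ is arbitrary, taking a unit diffusion coefficient does not restrict the viscosity.

To discretize in time with $n$ steps, set $h\coloneqq T/n$, $\ell\coloneqq\sqrt h$, $t_k\coloneqq kh$ and $\tau_t\coloneqq h\lfloor t/h\rfloor$. Let $G_u$ be the centered Gaussian density with covariance $uI$, and let $K_r\coloneqq G_{r^2}*K$. The Euler-Maruyama schemes of \eqref{eq:ps} and \eqref{eq:mv} are
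\begin{align}
X^{N,n,i}_t&=X^i_0+\frac1N\sum_{j\ne i}\int_0^tK_\ell(X^{N,n,i}_{\tau_s}-X^{N,n,j}_{\tau_s})\dd s+B^i_t,\label{eq:euler}\\
Y^n_t&=Y_0+\int_0^tK_\ell*\rho^n_{\tau_s}(Y^n_{\tau_s})\dd s+B_t,\qquad\rho^n_s\text{ is the density of }Y^n_s.\label{eq:mfeuler}
\end{align}
The kernel is smoothed at the scale of one Brownian increment, so no further parameter is involved. In the examples \eqref{eq:examples}, $K_\ell(x)=(1-e^{-|x|^2/(2h)})K(x)$. For the first of them, \eqref{eq:euler} is Chorin's random vortex method \cite{Ch} with Gaussian blobs.

Our aim is to expand the error made when $\rho_T$ is replaced by the empirical measure $\mu^N_T$ of $X^N_T$ or $\mu^{N,n}_T$ of $X^{N,n}_T$. Theorem~\ref{thm:main} states that, for a smooth functional $\cU$ on probability measures and every $m$,
\begin{align*}
\E[\cU(\mu^N_T)]-\cU(\rho_T)&=\sum_{a=1}^m\frac{C_a}{N^a}+\cO\Big(\frac1{N^{m+1}}\Big),\\
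\E[\cU(\mu^{N,n}_T)]-\cU(\rho_T)&=\sum_{i=1}^m\frac{A_i}{n^i}+\sum_{a=1}^m\frac{C_a(n)}{N^a}+\cO\Big(\frac1{n^{m+1}}+\frac1{N^{m+1}}\Big),
\end{align*}
where $C_a(n)\to C_a$. In the second line, $\rho_0$ is smooth and $n$ is at most an arbitrary power of $N$.

We first recall what is known for regular interactions. The expansion in the time-step is due to Talay and Tubaro \cite{TT}. Jourdain and Le \cite{JL} extended it to nonlinear functionals and to McKean-Vlasov SDEs with smooth coefficients. Under assumptions of the same kind, Chassagneux, Szpruch and Tse \cite{CST} proved the expansion in $1/N$, and Frikha and Song \cite{FS} bounded the error of the fully discrete scheme by $C(1/n+1/N)$. These three papers use derivatives of the master equation on the whole Wasserstein space. This tool is not available for \eqref{eq:examples}, since $K*\mu$ is not even bounded when $\mu$ has atoms. Methods based on the BBGKY hierarchy need less regularity. They give the rate $1/N$ in Lacker \cite{La}, and expansions to every order for bounded interactions in Paul and Pulvirenti \cite{PP} and in Hess-Childs and Rowan \cite{HR}.

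Much less is known for singular kernels. The vortex system is well posed by Osada \cite{Os}, and its convergence was proved in \cite{FHM} under weak assumptions. The entropy method of Jabin and Wang \cite{JW} gives the rate $N^{-1/2}$ for its marginals (see \cite{FW} for the whole plane), and its Gaussian fluctuations are described in \cite{WZZ}. S.~Wang \cite{Wa} reached the rate $1/N$ when the viscosity is large. For the Keller-Segel system, Fournier and Jourdain \cite{FJ} constructed weak solutions, and Bresch, Jabin and Wang \cite{BJW} obtained a polynomial rate in the subcritical regime. Duerinckx and Jabin \cite{DJ} identified the first correction to the mean-field limit for square-integrable kernels, a class which excludes \eqref{eq:examples}. They point out that the optimal bound $N^{1-k}$ on the $k$-particle correlations has been out of reach for singular interactions. Strong rates for systems with mollified kernels can be found in \cite{Lo,ORT}.

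To our knowledge, the following three points are new.
\begin{itemize}
\item The weak error of \eqref{eq:ps} has an expansion to every order for critically singular kernels. There is no cutoff and no restriction on the strength or the sign of the interaction. All weak solutions have the same expansion.
\item Consequently, the rate $1/N$ and the bound $N^{1-k}$ on cumulants hold for the vortex model at every viscosity, and for weak solutions of the Keller-Segel system as long as the limit is bounded. These estimates are against test functions and for fixed $k$, whereas \cite{La,HR,Wa} use stronger norms.
\item The random vortex method \eqref{eq:euler} has weak error $\cO(1/n+1/N)$, and Romberg extrapolation raises this to any order.
\end{itemize}

The proof has three stages. We first show that the law of \eqref{eq:euler} is dominated by that of independent particles, up to a power of $N$. This crude bound closes a hierarchy on the path space and yields an expansion whose constants grow like powers of $\log n$. We then show that, for fixed $N$, the law at time $T$ is stable as $n\to\infty$, again up to a power of $N$. Comparing several values of $N$ removes the logarithms and the discretization together. Girsanov's theorem was combined with symmetric statistics by Sznitman \cite{Sz}, and was applied on short time intervals to a subcritical singular interaction in \cite{JTT}. Our estimate on close encounters follows \cite{FJ}, and the expansion in the time-step follows Strang \cite{St}.

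We use the following conventions.
\begin{itemize}
\item $C$ and $c$ denote positive constants. They may depend on $d,T,K,\rho$ and on the parameters fixed in a statement, but never on $N$ or $n$.
\item We take $n\ge\max(3,T)$ and write $L\coloneqq\log n$.
\item For $r\ge0$, $w_r(x)\coloneqq\max\{1,1/\max(|x|,r)\}$, with $w_0(0)=\infty$.
\item $\cP(\R^d)$ is the set of probability measures on $\R^d$. It carries the distance $\sd(\mu,\nu)\coloneqq\sup\int\phi\dd(\mu-\nu)$, the supremum being over $1$-Lipschitz functions with $|\phi|\le1$.
\item By Gronwall's lemma we mean the following fact. If a bounded function $g\ge0$ satisfies $g(t)\le a+C\int_0^t(t-s)^{-1/2}g(s)\dd s$ on $[0,T]$, then $g\le C'a$, where $C'$ depends only on $C$ and $T$.
\end{itemize}

\section{Calculus on $\cP(\R^d)$ and on the path space}\label{sec:calc}

\subsection{Smooth functionals}

\begin{definition}\label{def:smooth}
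A map $\cU\colon\cP(\R^d)\to\R$ is \emph{smooth} if there are measurable functions $\cU_r\colon\cP(\R^d)\times(\R^d)^r\to\R$, $r\in\N$, with $\cU_0=\cU$, such that each $\cU_r$ is bounded together with all its derivatives in the space variables, and
\[
\cU_r(\mu;x)-\cU_r(\nu;x)=\int_0^1\!\!\int\cU_{r+1}(\nu+\lambda(\mu-\nu);x,y)\,(\mu-\nu)(\mathrm dy)\dd\lambda .
\]
\end{definition}

Iterating this identity, and integrating one variable at a time in the remainder, we get
\begin{equation}\label{eq:taylor}
\Big|\cU(\mu)-\sum_{r<R}\frac1{r!}\int\cU_r(\nu;\cdot)\dd(\mu-\nu)^{\otimes r}\Big|\le C_R\,\sd(\mu,\nu)^R\qquad\text{for all }R\ge1.
\end{equation}

\begin{definition}\label{def:obs}
An \emph{observable} is a sequence of functions $f_N\colon(\R^d)^N\to\R$ of one of the following two types.
\begin{enumerate}
\item[(a)] $f_N(x)=\phi(x^1,\ldots,x^k)$, where $k$ is fixed and $\phi$ is bounded and Lipschitz. We then set $\cU(\mu)\coloneqq\int\phi\dd\mu^{\otimes k}$.
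\item[(b)] $f_N(x)=\cU(\frac1N\sum_i\delta_{x^i})$, where $\cU$ is smooth.
\end{enumerate}
\end{definition}

In both cases $f_N$ is bounded and Lipschitz, uniformly in $N$.

\subsection{Singular kernels}

The following assumption is in force in the whole paper.

\begin{assumption}\label{ass}
\begin{enumerate}
\item $K$ is $C^1$ on $\R^d\setminus\{0\}$ and satisfies $|K|\le\kappa w_0$ and $|\nabla K|\le\kappa w_0^2$ for some $\kappa<\infty$. We set $K(0)=0$ and $K_0=K$.
\item $\rho_0$ has a finite second moment, and \eqref{eq:mv} has a weak solution on $[0,T]$ with $\sup_{t\le T}\|\rho_t\|_\infty<\infty$.
\end{enumerate}
\end{assumption}

Let $\rho_0$ be bounded with a finite second moment. Then the second condition holds for every $T$ in the Navier-Stokes case, by the maximum principle. In the Keller-Segel case it holds up to the blow-up time.

\begin{lemma}\label{lem:kernel}
For $r,r'\in[0,1]$, $u>0$, $a\in(0,2)$ and $x,y\neq0$,
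\begin{gather}
G_u*w_0^a\le Cw_{\sqrt u}^a,\qquad G_u*w_\ell^2\le C\Big(1+\frac L{u+h}\Big),\label{eq:heatw}\\
|K_r|\le Cw_r,\qquad\|K*f\|_\infty\le C(\|f\|_{L^1}+\|f\|_{L^3}),\label{eq:Kbound}\\
|K_r(x)-K_{r'}(y)|\le C(r+r'+|x-y|)^{1/2}\big(w_r(x)^{3/2}+w_{r'}(y)^{3/2}\big).\label{eq:Kholder}
\end{gather}
\end{lemma}

\begin{lemma}\label{lem:mf}
There is $n_0$ such that, for $n\ge n_0$,
\[
\sup_{t\le T}\big(\|\rho^n_t\|_\infty+\|K_\ell*\rho^n_t\|_\infty\big)\le C,\qquad\|\rho^n_T-\rho_T\|_{L^1}\le Cn^{-1/12}.
\]
Moreover, for $s<t$, the conditional law of $Y^n_t$ given $\cF_s$ has a density bounded by $CG_{2(t-s)}(\cdot-Y^n_s)$.
\end{lemma}

From now on $n\ge n_0$. The next lemma is where the criticality of the kernel appears. The second moment in (1) diverges logarithmically when $d=2$, but the correlation in (2) is integrable in time, uniformly in $n$.

\begin{lemma}\label{lem:occ}
Let $z\colon[0,T]\to\R^d$ be deterministic and measurable, and let $\omega_t\coloneqq w_\ell(z_t-Y^n_{\tau_t})$. With constants independent of $z$:
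\begin{enumerate}
\item $\E[\omega_t^a]\le C_a$ for $a\in(0,2)$, and $\E[\omega_t^2]\le CL$.
\item $\E[\omega_s\omega_t]\le C|t-s|^{-1/4}$.
\item $\|\int_0^T\omega_t^2\dd t\|_{L^p(\PP)}\le CpL^2$ for every $p\ge1$, with $C$ independent of $p$. The same bound holds with $Y^n_t$ in place of $Y^n_{\tau_t}$.
\end{enumerate}
\end{lemma}

\subsection{Canonical functions of several paths}

Let $Q$ be the law of $Y^n$ on $\cC\coloneqq C([0,T];\R^d)$, and let $X^1,X^2,\ldots$ be the coordinates on products of $\cC$. We write $\|\cdot\|_q$ for the $L^q$ norm under a product of copies of $Q$. For $x,y\in\cC$, let
\[
v_t(x)\coloneqq K_\ell*\rho^n_{\tau_t}(x_{\tau_t}),\qquad\Gamma_t(x,y)\coloneqq K_\ell(x_{\tau_t}-y_{\tau_t})-v_t(x).
\]
Then
\begin{equation}\label{eq:Gamma}
\int\Gamma_t(x,y)\,Q(\mathrm dy)=0,\qquad|v_t(x)|\le C,\qquad|\Gamma_t(x,y)|\le Cw_\ell(x_{\tau_t}-y_{\tau_t}).
\end{equation}

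Let $\cH_j\coloneqq\bigcap_{q<\infty}L^q(Q^{\otimes j})$, and let $E_i$ denote integration of the $i$-th variable against $Q$. A function $\psi\in\cH_j$ is \emph{canonical} if $E_i\psi=0$ for every $i\le j$. These functions form the space $\cH^0_j$, and $\cH^0_0\coloneqq\R$. Every $\psi\in\cH_j$ has the Hoeffding decomposition
\begin{equation}\label{eq:hoeff}
\psi=\sum_{S\subset\{1,\ldots,j\}}\psi_S,\qquad\psi_S\coloneqq\prod_{i\in S}(I-E_i)\prod_{i\notin S}E_i\,\psi,
\end{equation}
where $\psi_S$ is a canonical function of the variables in $S$ and $\|\psi_S\|_q\le2^{|S|}\|\psi\|_q$.

Under $Q^{\otimes j}$, the processes $W^i_t\coloneqq X^i_t-X^i_0-\int_0^tv_s(X^i)\dd s$ are independent Brownian motions. Together with the initial positions, they generate the canonical filtration. By martingale representation and the Burkholder-Davis-Gundy inequality, every $\psi\in\cH_j$ satisfies, for $q\ge2$,
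\begin{equation}\label{eq:repr}
\psi=\E_{Q^{\otimes j}}[\psi\,|\,\cF_0]+\sum_{i=1}^j\int_0^TZ^i_t\cdot\mathrm dW^i_t,\qquad\Big\|\Big(\int_0^T|Z_t|^2\dd t\Big)^{1/2}\Big\|_q\le C\|\psi\|_q .
\end{equation}
For $\psi\in\cH^0_j$ with $j\ge1$, we set
\[
\psi^i(x^1,\ldots,x^{j+1})\coloneqq\int_0^TZ^i_t(x^1,\ldots,x^j)\cdot\Gamma_t(x^i,x^{j+1})\dd t
\]
and
\begin{gather*}
\sB\psi\coloneqq\sum_{i=1}^j\psi^i,\qquad\sR\psi\coloneqq\sum_{i=1}^j(I-E_i)\psi^i,\qquad\sA\psi\coloneqq\sum_{i=1}^j(E_i\psi^i)\big|_{x^{j+1}=x^i},\\
\sD\psi\coloneqq\sum_{i=1}^j\int_0^TZ^i_t\cdot\Big(\sum_{l\le j,\,l\ne i}\Gamma_t(x^i,x^l)-v_t(x^i)\Big)\dd t .
\end{gather*}
In the definition of $\sA$, the function $E_i\psi^i$ does not depend on $x^i$, and its variable $x^{j+1}$ is renamed $x^i$. The operator $\sA$ corresponds to the linearized mean-field equation. It is essential that its resolvent is bounded without any factor $L$.

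\begin{lemma}\label{lem:ops}
Let $j\ge1$ and $q\ge2$.
\begin{enumerate}
\item If $\psi\in\cH^0_j$, then $\sA\psi\in\cH^0_j$, $\sR\psi\in\cH^0_{j+1}$, and
\[
\|\sB\psi\|_q+\|\sR\psi\|_q+\|\sD\psi\|_q\le CL\|\psi\|_{2q}.
\]
\item $I-\sA$ is invertible on $\cH^0_j$, and $\|(I-\sA)^{-1}\phi\|_q\le C\|\phi\|_q$.
\end{enumerate}
\end{lemma}

Let $P$ be the law of $X^{N,n}$ on $\cC^N$. As $K_\ell$ is bounded, Girsanov's theorem gives $\mathrm dP=\cE_T\dd Q^{\otimes N}$, where
\begin{gather*}
\cE_t\coloneqq\exp\Big(\sum_{i=1}^N\int_0^tD^i_s\cdot\mathrm dW^i_s-\frac12S_t\Big),\qquad S_t\coloneqq\sum_{i=1}^N\int_0^t|D^i_s|^2\dd s,\\
D^i_t\coloneqq\frac1N\sum_{l\ne i}\Gamma_t(X^i,X^l)-\frac1Nv_t(X^i).
\end{gather*}
The following theorem is the a priori estimate on which the expansion rests.

\begin{theorem}\label{thm:dom}
Let $\beta,M\ge1$. There are $q\in[2,\infty)$ and $N_0$ with the following property. If $N\ge N_0$ and $n\le N^\beta$, there is a stopping time $\sigma\le T$, invariant under permutations of the particles, such that the probability measure $P^*\coloneqq\cE_\sigma Q^{\otimes N}$ satisfies
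\begin{equation}\label{eq:dom}
P^*(\sigma<T)=P(\sigma<T)\le CN^{-M},\qquad\E_{P^*}|F|\le N\|F\|_q\quad\text{for all }F .
\end{equation}
In particular, for bounded $F$,
\begin{equation}\label{eq:dom2}
|\E_PF-\E_{P^*}F|\le CN^{-M}\sup|F|,\qquad\E_P|F|\le N\|F\|_q+CN^{-M}\sup|F| .
\end{equation}
\end{theorem}

The lemmas of this section are proved in Section~\ref{sec:aux}, and Theorem~\ref{thm:dom} in Section~\ref{sec:dom}.

\section{Main result}\label{sec:main}

Let $\cS$ be the space of smooth functions on $\R^d$ all of whose derivatives, of order $\ge 0$, belong to $L^1\cap L^\infty$.

\begin{theorem}\label{thm:main}
Let Assumption~\ref{ass} hold and let $(f_N)$ be an observable. There are real numbers $C_a$ and $C_a(n)$, for $a\in\N$ and $n\ge n_0$, with $C_0=\cU(\rho_T)$ and $C_0(n)=\cU(\rho^n_T)$, such that the following holds for every $m\in\N$.
\begin{enumerate}
\item Every weak solution of \eqref{eq:ps} satisfies
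\[
\Big|\E[f_N(X^N_T)]-\sum_{a=0}^m\frac{C_a}{N^a}\Big|\le\frac C{N^{m+1}} .
\]
\item For every $\beta\ge1$ and all $n_0\le n\le N^\beta$,
\[
\Big|\E[f_N(X^{N,n}_T)]-\sum_{a=0}^m\frac{C_a(n)}{N^a}\Big|\le\frac C{N^{m+1}} .
\]
Moreover, $|C_a(n)-C_a|\le Cn^{-1/(4a+25)}$.
\item If $\rho_0\in\cS$, there are constants $A_1,A_2,\ldots$ such that
\[
C_0(n)=\cU(\rho_T)+\sum_{i=1}^m\frac{A_i}{n^i}+\cO\Big(\frac1{n^{m+1}}\Big).
\]
\end{enumerate}
For observables of type \textup{(a)} with a given $k$, the constants $C$ are uniform over $1$-Lipschitz functions with $|\phi|\le1$.
\end{theorem}

\begin{corollary}\label{cor:cum}
Let Assumption~\ref{ass} hold, let $X^N$ be a weak solution of \eqref{eq:ps} and let $k\ge1$.
\begin{enumerate}
\item The bounded-Lipschitz distance between the law of $(X^{N,1}_T,\ldots,X^{N,k}_T)$ and $\rho_T^{\otimes k}$ is $\cO(1/N)$.
\item Let $\phi_1,\ldots,\phi_k\in C_b^\infty(\R^d)$, and let the indices $i_1,\ldots,i_k$ take exactly $p$ distinct values. The joint cumulant of $\phi_1(X^{N,i_1}_T),\ldots,\phi_k(X^{N,i_k}_T)$ is $\cO(N^{1-p})$. Hence the joint cumulant of $\int\phi_1\dd\mu^N_T,\ldots,\int\phi_k\dd\mu^N_T$ is $\cO(N^{1-k})$.
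\end{enumerate}
\end{corollary}

The theorem follows from three propositions. The first one is the expansion for the scheme, with logarithmic losses.

\begin{proposition}\label{prop:exp}
There are real numbers $C_a(n)$, with $C_0(n)=\cU(\rho^n_T)$, such that for all $m\in\N$, $\beta\ge1$, $N$ large enough and $n\le N^\beta$,
\[
\Big|\E[f_N(X^{N,n}_T)]-\sum_{a=0}^m\frac{C_a(n)}{N^a}\Big|\le\frac{CL^c}{N^{m+1}} .
\]
\end{proposition}

The second one compares different time-steps for the same $N$. Its point is that the powers of $N$ do not depend on $\beta$.

\begin{proposition}\label{prop:comp}
Let $\beta\ge1$, let $N$ be large enough and let $n\le N^\beta$. If $f\colon(\R^d)^N\to[-1,1]$ is $N^2$-Lipschitz, then, with $C$ independent of $f$,
\begin{enumerate}
\item $|\E[f(X^{N,n}_T)]-\E[f(X^{N,n'}_T)]|\le CN^5n^{-1/4}$ for $n\le n'\le2n$;
\item $|\E[f(X^{N,n}_T)]-\E[f(X^N_T)]|\le CN^6n^{-1/12}$ for every weak solution of \eqref{eq:ps}.
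\end{enumerate}
\end{proposition}

The third one concerns the mean-field scheme alone.

\begin{proposition}\label{prop:tt}
If $\rho_0\in\cS$, there are $r_1,r_2,\ldots\in\cS$ such that, for every $m$,
\[
\Big\|\rho^n_T-\rho_T-\sum_{i=1}^mh^ir_i\Big\|_{L^1}\le Ch^{m+1}.
\]
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
\emph{Step 1: the coefficients converge.} Fix $a$. Let $n$ be large, $n\le n'\le2n$ and $N\coloneqq\lceil n^{1/(4a+24)}\rceil$, so that $N^5n^{-1/4}\le CN^{-a-1}$. Consider the polynomial
\[
\pi(z)\coloneqq\sum_{i=0}^a(C_i(n)-C_i(n'))z^i .
\]
Apply Propositions~\ref{prop:exp} and~\ref{prop:comp}(1) with $\beta=4a+25$ and with $jN$ particles, for $j=1,\ldots,a+1$. This gives $|\pi(1/(jN))|\le CL^cN^{-a-1}$. By Lagrange interpolation at these $a+1$ points, the coefficient of $z^a$ satisfies
\[
|C_a(n)-C_a(n')|\le CL^cN^{-1}\le Cn^{-1/(4a+25)} .
\]
Summing over dyadic ranges of $n$ shows that $C_a(n)$ has a limit $C_a$, with the rate claimed in (2). In particular $C_a(n)$ is bounded in $n$. Lemma~\ref{lem:mf} gives $C_0=\cU(\rho_T)$.

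\emph{Step 2: proof of (2).} Apply Proposition~\ref{prop:exp} at order $m+1$. The last term of the sum is $\cO(N^{-m-1})$ by Step~1. So is the remainder, because $L\le\beta\log N$. Small values of $N$ are absorbed in the constant.

\emph{Step 3: proof of (1).} Take $n=N^\beta$, where the integer $\beta$ satisfies $\beta\ge12(m+7)$ and $\beta\ge(4m+25)(m+1)$. By Proposition~\ref{prop:comp}(2), $X^N_T$ can be replaced by $X^{N,n}_T$ at a cost $\cO(N^{-m-1})$. By Step~1, $C_a(n)$ can be replaced by $C_a$, for $a\le m$, at the same cost. Now use (2).

\emph{Step 4: proof of (3).} Insert Proposition~\ref{prop:tt} into \eqref{eq:taylor} with $\nu=\rho_T$, or directly into $\int\phi\dd(\rho^n_T)^{\otimes k}$ for an observable of type (a).
\end{proof}

\begin{remark}
Let $\lambda_1,\ldots,\lambda_{m+1}$ solve $\sum_j\lambda_jj^{-a}=\mathbf 1_{\{a=0\}}$ for $0\le a\le m$. If $\rho_0\in\cS$ and $n\le N^\beta$, then (2) and (3) give
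\[
\sum_{i,j=1}^{m+1}\lambda_i\lambda_j\,\E[\cU(\mu^{iN,jn}_T)]=\cU(\rho_T)+\cO(N^{-m-1}+n^{-m-1}).
\]
Indeed, the sum over $i$ cancels the terms $C_a(jn)$ with $1\le a\le m$ exactly. Thus the rate of convergence of $C_a(n)$, which we have not optimized, plays no role in the extrapolation.
\end{remark}

\begin{remark}
The proof uses \eqref{eq:ps} only up to the time $\zeta$ defined in Section~\ref{sec:comp}, at which more than $N^{1/4}$ particles gather within a distance of order $1/N$. Part (1) therefore holds for any continuous adapted process that solves \eqref{eq:ps} up to that time. This matters for attractive kernels, for which the system may collapse.
\end{remark}

\subsection{Proof of Proposition~\ref{prop:exp}}

Let $P^*$, $\sigma$ and $q$ be given by Theorem~\ref{thm:dom} with $M=2m+3$. The particles are exchangeable under $P^*$. For $\phi\in\cH_j$, write $\langle\phi\rangle\coloneqq\E_{P^*}[\phi(X^1,\ldots,X^j)]$.

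\emph{Step 1: canonical functions of high degree are negligible.} Let $\phi\in\cH^0_j$. Take disjoint sets $J_1,\ldots,J_j$ of $N'\coloneqq\lfloor N/j\rfloor$ indices each. By exchangeability, $\langle\phi\rangle=\E_{P^*}F$, where
\[
F\coloneqq(N')^{-j}\sum_{i_1\in J_1,\ldots,i_j\in J_j}\phi(X^{i_1},\ldots,X^{i_j}).
\]
Under $Q^{\otimes N}$, the sum over any one index is, conditionally on the other blocks, a sum of independent centered variables. Applying the Marcinkiewicz-Zygmund inequality $j$ times gives $\|F\|_q\le CN^{-j/2}\|\phi\|_q$. By \eqref{eq:dom},
\begin{equation}\label{eq:apriori}
|\langle\phi\rangle|\le CN^{1-j/2}\|\phi\|_q .
\end{equation}

\emph{Step 2: the hierarchy.} Let $\phi\in\cH^0_j$ with $j\ge1$, and let $\psi\coloneqq(I-\sA)^{-1}\phi$. Under $P^*$, the processes $W^i-\int_0^{\cdot\wedge\sigma}D^i_t\dd t$ are Brownian motions. The first term in \eqref{eq:repr} has zero mean, because $P^*=Q^{\otimes N}$ on $\cF_0$ and $\psi$ is canonical. The integrands $Z^i$ are square integrable under $P^*$ by \eqref{eq:dom}. Hence
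\[
\langle\psi\rangle=\sum_{i=1}^j\E_{P^*}\int_0^\sigma Z^i_t\cdot D^i_t\dd t .
\]
By \eqref{eq:Gamma} and Lemma~\ref{lem:occ}(3), $\|(\int_0^T|D^i_t|^2\dd t)^{1/2}\|_{4q}\le CL$. By the Cauchy-Schwarz inequality and \eqref{eq:dom}, replacing $\sigma$ by $T$ therefore costs at most
\[
P^*(\sigma<T)^{1/2}\,N^{1/2}\Big\|\sum_{i=1}^j\int_0^T|Z^i_t||D^i_t|\dd t\Big\|_{2q}\le CN^{-m-1}L\|\phi\|_{4q}.
\]
In the sum defining $D^i$, we separate the indices $l\le j$ from the $N-j$ others. By exchangeability,
\[
\langle\psi\rangle=\Big(1-\frac jN\Big)\langle\sB\psi\rangle+\frac1N\langle\sD\psi\rangle+\cO\big(N^{-m-1}L\|\phi\|_{4q}\big),\qquad\langle\sB\psi\rangle=\langle\sA\psi\rangle+\langle\sR\psi\rangle .
\]
Since $\psi-\sA\psi=\phi$, we arrive at
\begin{equation}\label{eq:hier}
\langle\phi\rangle=\langle\sR\psi\rangle+\frac1N\langle\sD\psi-j\sB\psi\rangle+\cO\big(N^{-m-1}L\|\phi\|_{4q}\big).
\end{equation}

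\emph{Step 3: iteration.} Let $\phi$ be a bounded measurable function on $\cC^k$. By \eqref{eq:hoeff} and exchangeability, $\langle\phi\rangle$ is a sum of terms $N^{-a}\langle\phi'\rangle$ with $a=0$ and $\phi'\in\cH^0_j$, $j\le k$. Call such a term \emph{final} if $j=0$, or $a\ge m+2$, or $j\ge2m+4$.

To each term that is not final, apply \eqref{eq:hier}, and then apply \eqref{eq:hoeff} to $\sD\psi-j\sB\psi$. Every new term has either the same exponent $a$ and degree $j+1$, or exponent $a+1$. Hence all terms are final after a number of generations that depends only on $m$. The functions produced do not depend on $N$. By Lemma~\ref{lem:ops}, their $L^p$ norms are at most $C_pL^c\sup|\phi|$ for every $p<\infty$.

By \eqref{eq:apriori}, the final terms with $j\ge1$ are $\cO(L^cN^{-m-1}\sup|\phi|)$. The final terms with $j=0$ are constants multiplied by $N^{-a}$. With \eqref{eq:dom2}, we get numbers $c_a(\phi)$, independent of $N$, such that
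\begin{equation}\label{eq:pathexp}
\Big|\E_P[\phi(X^1,\ldots,X^k)]-\sum_{a=0}^m\frac{c_a(\phi)}{N^a}\Big|\le\frac{CL^c}{N^{m+1}}\sup|\phi|,\qquad|c_a(\phi)|\le CL^c\sup|\phi| .
\end{equation}
Since $\sR$ never produces a constant, $c_0(\phi)=\int\phi\dd Q^{\otimes k}$. Letting $N\to\infty$ with $n$ fixed shows that the $c_a(\phi)$ depend neither on $m$ nor on $\beta$. This settles observables of type (a).

\emph{Step 4: smooth functionals.} Let $\mu\coloneqq\frac1N\sum_i\delta_{X^i_T}$ and $\xi\coloneqq\sd(\mu,\rho^n_T)$. The second moments of $\rho^n_T$ are bounded. Cutting $[-\lambda,\lambda]^d$ into cubes of side about $1/\lambda$ gives $\|\xi\|_1\le C(\lambda^{-1}+\lambda^dN^{-1/2})$ for $\lambda\ge1$. We optimize in $\lambda$ and use McDiarmid's inequality, which gives $\|\xi\|_p\le C_pN^{-1/(2d+2)}$ for every $p$. By \eqref{eq:dom2},
\[
\E_P[\xi^R]\le CN^{-m-1}\qquad\text{for }R=(2d+2)(m+2).
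\]
Now use \eqref{eq:taylor} with $\nu=\rho^n_T$. Expand each power $(\mu-\nu)^{\otimes r}$, and group the particle indices according to their coincidences. The expectation of each term becomes a finite combination of expectations of uniformly bounded functions of at most $r$ distinct particles. The weights are polynomials in $1/N$ that do not depend on $n$. We conclude by \eqref{eq:pathexp}. As before, the coefficients do not depend on $m$ and $\beta$, and $C_0(n)=\cU(\rho^n_T)$ because $\xi\to0$ in $P$-probability. \qed

\subsection{Proof of Proposition~\ref{prop:comp}}\label{sec:comp}

By mollification, we may assume that $f$ is smooth with bounded derivatives of all orders.

For $r>0$, let $\cG_r$ be the set of $x\in(\R^d)^N$ such that, for every $i$, at most $N^{1/4}$ indices $j\ne i$ satisfy $|x^i-x^j|<r/N$. These sets are closed and decrease with $r$. By the triangle inequality, for $0<s<r$,
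\begin{equation}\label{eq:G}
x\in\cG_r,\quad\max_i|x^i-y^i|\le\frac s{2N}\quad\Longrightarrow\quad y\in\cG_{r-s}.
\end{equation}
So there are $[0,1]$-valued functions $\chi$ and $f_0$, with bounded derivatives of all orders and Lipschitz constants at most $CN$, such that
\[
\chi=1\text{ on }\cG_3,\quad\chi=0\text{ outside }\cG_2,\qquad f_0=0\text{ on }\cG_6,\quad f_0=1\text{ outside }\cG_5 .
\]
Let $b^i(x)\coloneqq\frac1N\sum_{j\ne i}K_\ell(x^i-x^j)$, and let $u_f$ be the bounded smooth solution on $[0,T]\times(\R^d)^N$ of
\[
\partial_su_f=\tfrac12\Delta u_f+\chi b\cdot\nabla u_f,\qquad u_f(0,\cdot)=f .
\]
We have $|u_f|\le1$, and $u_f\ge0$ if $f\ge0$. Set $\Pi_tf\coloneqq\int u_f(t,\cdot)\dd\rho_0^{\otimes N}$. We will compare all our processes with this quantity.

\emph{Step 1: $\|\nabla u_f\|_\infty\le2N^2$.} Let $H_s$ be the heat semigroup on $(\R^d)^N$ and $s_0\coloneqq N^{-4}$. We first show that
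\begin{equation}\label{eq:kato}
H_s(|\chi b|^2)\le C\Big(N^3+\frac{N^{-1/2}L}{s+h}\Big)\qquad\text{for }s\le s_0 .
\end{equation}
Fix $x$ and let $y^i\coloneqq x^i+B^i_s$. The event $\{\max_i|B^i_s|>1/(4N)\}$ has probability at most $CNe^{-cN^2}$. Since $|b|^2\le CN^{1+\beta}$, its contribution is bounded. Outside this event, $\chi(y)\ne0$ forces $x\in\cG_1$ by \eqref{eq:G}, so we may assume $x\in\cG_1$. Write $j\sim i$ if $j\ne i$ and $|x^i-x^j|<1/N$. Each $i$ has at most $N^{1/4}$ such neighbors, and all other $j$ satisfy $|y^i-y^j|\ge1/(2N)$. Thus
\[
|b^i(y)|^2\le CN^2+CN^{-7/4}\sum_{j\sim i}w_\ell(y^i-y^j)^2 .
\]
Summing over $i$ and using \eqref{eq:heatw} gives \eqref{eq:kato}.

We have $|\nabla H_sg|\le s^{-1/2}(H_sg^2)^{1/2}$, with no dependence on the dimension. Let $\Lambda\coloneqq\|\nabla u_f\|_\infty<\infty$. In Duhamel's formula over an interval of length at most $s_0$, the drift term contributes to $|\nabla u_f|$ at most
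\[
C\Lambda\int_0^{s_0}s^{-1/2}\Big(N^{3/2}+\frac{N^{-1/4}L^{1/2}}{(s+h)^{1/2}}\Big)\dd s\le C\Lambda\big(N^{-1/2}+N^{-1/4}L^{3/2}\big)\le\frac\Lambda2
\]
for large $N$. At a time $s\le s_0$, we start the formula from $0$, and the free term is at most $\|\nabla f\|_\infty\le N^2$. At a time $s>s_0$, we start it from $s-s_0$, and the free term is at most $s_0^{-1/2}=N^2$. Hence $\Lambda\le N^2+\Lambda/2$.

Let now $X$ be an It\^o process with unit diffusion matrix, drift $V$ and initial law $\rho_0^{\otimes N}$, and let $\zeta$ be a stopping time. It\^o's formula and the gradient bound give
\begin{equation}\label{eq:duality}
\big|\E[u_f(t-t\wedge\zeta,X_{t\wedge\zeta})]-\Pi_tf\big|\le2N^2\,\E\int_0^{t\wedge\zeta}|V_s-(\chi b)(X_s)|\dd s .
\end{equation}
Below we write $X^{ij}\coloneqq X^i-X^j$.

\emph{Step 2: the schemes.} Let $X=X^{N,n'}$ with $n\le n'\le2n$, and let $\ell'$, $\tau'$ be the corresponding parameters. In this step, $Q$ and Theorem~\ref{thm:dom} refer to $n'$, and $M$ is as large as we wish.

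Under $Q^{\otimes N}$, the probability that $X_t\notin\cG_6$ is at most $N\binom Nk(CN^{-d})^k\le N(C/N)^k$, where $k=\lfloor N^{1/4}\rfloor+1$. By \eqref{eq:dom2},
\begin{equation}\label{eq:bad}
\PP(X_t\notin\cG_6)\le CN^{-M}\qquad\text{for all }t\le T.
\end{equation}
Next, let $F\coloneqq\int_0^T|K_{\ell'}(X^{12}_{\tau'_s})-K_\ell(X^{12}_s)|\dd s$, so that $F\le C/\ell$. As the drift under $Q$ is bounded, $\|\sup_s|X^{12}_s-X^{12}_{\tau'_s}|\|_p\le C_p\ell L^{1/2}$ for every $p$. With \eqref{eq:Kholder} and Lemma~\ref{lem:occ}(3), this gives $\|F\|_q\le C\ell^{1/2}L^3$. By \eqref{eq:dom2} and \eqref{eq:bad}, for $M$ large in terms of $\beta$,
\[
\E\int_0^T|V_s-(\chi b)(X_s)|\dd s\le N\E F+\frac{CN}\ell\int_0^T\PP(X_s\notin\cG_3)\dd s\le CN^3\ell^{1/2}.
\]
Then \eqref{eq:duality} with $\zeta=T$ yields
\begin{equation}\label{eq:schemecomp}
|\E[f(X^{N,n'}_t)]-\Pi_tf|\le CN^5\ell^{1/2}\qquad\text{for all }t\le T.
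\end{equation}
This proves (1). Together with \eqref{eq:bad}, it also shows that
\begin{equation}\label{eq:f0}
\Pi_tf_0\le CN^5\ell^{1/2}.
\end{equation}

\emph{Step 3: close encounters in the singular system.} Let $X=X^N$ be a weak solution of \eqref{eq:ps}, with drift $V$. Let $\zeta\coloneqq\inf\{t:X_t\notin\cG_3\}\wedge T$. We claim that
\begin{equation}\label{eq:krylov}
\E\int_0^\zeta\sum_{i\ne j}w_0(X^{ij}_s)^{3/2}\dd s\le CN^5 .
\end{equation}
Let $0<\eps\le N^{-3}$ and $\eta>0$. For $x\in\R^d$, set $r\coloneqq(|x|^2+\eta^2)^{1/2}$ and $g(x)\coloneqq-\exp(-\sqrt{r+\eps})$. Since $|\nabla r|\le1$ and $\Delta r\ge1/r$, we have $|g|\le1$, $|\nabla g|\le w_\eps^{1/2}$ and
\[
\Delta g\ge\frac14e^{-\sqrt{r+\eps}}\Big(\frac1{r\sqrt{r+\eps}}-\frac1{r+\eps}\Big)\ge\frac c{r\sqrt{r+\eps}}-C .
\]
Let $\zeta_R\coloneqq\zeta\wedge\inf\{t:\int_0^t|V_s|\dd s\ge R\}$. Apply It\^o's formula to $\sum_{i\ne j}g(X^{ij})$ on $[0,\zeta_R]$, and let $\eta\to0$. By Fatou's lemma,
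\begin{equation}\label{eq:J}
J\coloneqq\E\int_0^{\zeta_R}\sum_{i\ne j}(w_0w_\eps^{1/2})(X^{ij}_s)\dd s\le CN^2+C\,\E\int_0^{\zeta_R}\sum_i|V^i_s|\sum_{j\ne i}w_\eps^{1/2}(X^{ij}_s)\dd s .
\end{equation}
In particular, $J<\infty$.

Fix $s<\zeta$ and $i$, and let $\alpha\coloneqq\max_{j\ne i}w_0(X^{ij}_s)$ and $\alpha_\eps\coloneqq\min(\alpha,1/\eps)$. Since $X_s\in\cG_1$,
\[
|V^i_s|\le C(N^{-3/4}\alpha+N),\qquad\sum_{j\ne i}w_\eps^{1/2}(X^{ij}_s)\le N^{1/4}\alpha_\eps^{1/2}+N^{3/2}.
\]
If $\alpha\le N^3$, the product of these two bounds is at most $CN^4$. If $\alpha>N^3$, then $\alpha_\eps\ge N^3$, and the product is at most
\[
CN^{-1/2}\alpha\,\alpha_\eps^{1/2}\le CN^{-1/2}\sum_{j\ne i}(w_0w_\eps^{1/2})(X^{ij}_s).
\]
So \eqref{eq:J} gives $J\le CN^5+CN^{-1/2}J$, and $J\le CN^5$ for large $N$. Letting $R\to\infty$ and then $\eps\to0$ proves \eqref{eq:krylov}.

Before time $\zeta$ we have $\chi(X_s)=1$. Therefore \eqref{eq:Kholder}, \eqref{eq:krylov} and \eqref{eq:duality} give
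\begin{equation}\label{eq:stopped}
\big|\E[u_f(t-t\wedge\zeta,X_{t\wedge\zeta})]-\Pi_tf\big|\le CN^6\ell^{1/2}\qquad\text{for all }t\le T.
\end{equation}

\emph{Step 4: the exit probability.} Since $u_{f_0}\ge0$, \eqref{eq:stopped} and \eqref{eq:f0} imply
\[
\PP(t\le\zeta,\ X_t\notin\cG_5)\le CN^6\ell^{1/2}\qquad\text{for all }t\le T.
\]
Let $\delta\coloneqq\ell^{1/3}$ and $\underline\zeta\coloneqq\delta\lfloor\zeta/\delta\rfloor$. If $\zeta<T$, then $X_\zeta\notin\cG_4$ by \eqref{eq:G}. By \eqref{eq:G} again, one of the following three events then occurs.
\begin{itemize}
\item $X_{\underline\zeta}\notin\cG_5$. Summing over the possible values of $\underline\zeta$, this has probability at most $CN^6\ell^{1/2}/\delta$.
\item $|B^i_\zeta-B^i_{\underline\zeta}|>1/(4N)$ for some $i$. By Doob's inequality for fourth moments, this has probability at most $CN^5\delta$.
\item $\int_{\underline\zeta}^\zeta|V^i_s|\dd s>1/(4N)$ for some $i$. By H\"older's inequality, this implies $\int_0^\zeta|V^i_s|^{3/2}\dd s\ge cN^{-3/2}\delta^{-1/2}$. As $|V^i|^{3/2}\le\frac CN\sum_{j\ne i}w_0(X^{ij})^{3/2}$, \eqref{eq:krylov} bounds the probability by $CN^6\delta^{1/2}$.
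\end{itemize}
Hence $\PP(\zeta<T)\le CN^6\ell^{1/6}$. Finally,
\[
|\E[f(X_T)]-\E[u_f(T-\zeta,X_\zeta)]|\le2\PP(\zeta<T),
\]
and (2) follows from \eqref{eq:stopped} and \eqref{eq:schemecomp} with $t=T$ and $n'=n$. \qed

\subsection{Proof of Proposition~\ref{prop:tt}}

Let $\|f\|_{(k)}$ be the sum of the $L^1$ and $L^\infty$ norms of the derivatives of $f$ of order at most $k$. By \eqref{eq:Kbound},
\[
\|f\,K*g\|_{(k)}\le C\sum_{i=0}^k\|f\|_{(i)}\|g\|_{(k-i)},\qquad\|\nabla G_s*f\|_{(k)}\le Cs^{-1/2}\|f\|_{(k)} .
\]
The density $\rho$ satisfies $\rho_t=G_t*\rho_0-\int_0^t\nabla G_{t-s}*(\rho_s\,K*\rho_s)\dd s$. Picard iteration solves this equation uniquely, for a short time, in each norm $\|\cdot\|_{(k)}$. For $k\ge1$ the product estimate is linear in the highest norm. So Gronwall's lemma and induction on $k$ show that no norm blows up on $[0,T]$. Thus $\rho\in C^\infty([0,T];\cS)$, and
\[
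\partial_t\rho=F_1(\rho),\qquad F_1(r)\coloneqq\tfrac12\Delta r-\dv(r\,K*r).
\]
The same argument solves the linear equation $\partial_tr=F_1'(\rho)r+g$, $r(0)=0$, in $C^\infty([0,T];\cS)$, for every $g$ in this space.

\emph{Step 1: an approximate solution.} One step of \eqref{eq:mfeuler} is the map
\[
\Phi_h(r)\coloneqq G_h*\big((\id+hK_\ell*r)_\sharp r\big),
\]
where $\sharp$ denotes push-forward and $K_\ell*r=K*G_h*r$. Let $r\in\cS$ and $v\in C_b^\infty(\R^d;\R^d)$. For small $\lambda$, the map $\lambda\mapsto(\id+\lambda v)_\sharp r$ is smooth with values in $\cS$, and its derivative is $-\dv((\id+\lambda v)_\sharp(vr))$. The map $h\mapsto G_h*r$ is also smooth with values in $\cS$. By Taylor's formula,
\[
\Phi_h(r)=r+\sum_{j=1}^{m+1}h^jF_j(r)+\cO(h^{m+2})
\]
in $\cS$, uniformly on bounded sets, where the $F_j$ are continuous polynomial maps on $\cS$.

We look for $\tilde\rho_t=\rho_t+\sum_{i=1}^mh^ir_i(t)$, with $r_i(0)=0$, such that
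\begin{equation}\label{eq:consist}
\tilde\rho_{t+h}=\Phi_h(\tilde\rho_t)+\cO(h^{m+2}).
\end{equation}
Matching the coefficients of $h^{i+1}$ gives $\partial_tr_i=F_1'(\rho)r_i+g_i$, where $g_i\in C^\infty([0,T];\cS)$ depends only on $\rho,r_1,\ldots,r_{i-1}$. This determines the $r_i$ successively, and \eqref{eq:consist} holds.

\emph{Step 2: stability.} For $h\le s\le T$ and $|y|\le C$, we have $|\nabla G_s(z-hy)|\le C's^{-1/2}G_{2s}(z)$. Hence, for vector fields $v,v'$ bounded by $C$,
\begin{equation}\label{eq:push}
\big\|G_s*\big((\id+hv)_\sharp f-(\id+hv')_\sharp f\big)\big\|_{(0)}\le C'hs^{-1/2}\|v-v'\|_\infty\|f\|_{(0)} .
\end{equation}
Let $e_k\coloneqq\rho^n_{t_k}-\tilde\rho_{t_k}$, $v\coloneqq K_\ell*\rho^n_{t_k}$ and $v'\coloneqq K_\ell*\tilde\rho_{t_k}$. Both fields are bounded, by Lemma~\ref{lem:mf} for the first, and $\|v-v'\|_\infty\le C\|e_k\|_{(0)}$. By \eqref{eq:consist}, $e_{k+1}-G_h*e_k$ equals
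\[
G_h*\big((\id+hv)_\sharp e_k-e_k\big)+G_h*\big((\id+hv)_\sharp\tilde\rho_{t_k}-(\id+hv')_\sharp\tilde\rho_{t_k}\big)+\cO(h^{m+2}).
\]
Iterating from $e_0=0$ and using \eqref{eq:push}, we get
\[
\|e_k\|_{(0)}\le Ch^{m+1}+Ch\sum_{j<k}(t_k-t_j)^{-1/2}\|e_j\|_{(0)} .
\]
Gronwall's lemma, applied to the associated step function, gives $\|e_n\|_{(0)}\le Ch^{m+1}$. \qed

\subsection{Proof of Corollary~\ref{cor:cum}}

Part (1) is Theorem~\ref{thm:main}(1) with $m=0$.

In part (2), the last assertion follows from the first by multilinearity, since $\cO(N^p)$ tuples take $p$ distinct values. The cumulant in the first assertion is a polynomial in expectations of observables of type (a). By Theorem~\ref{thm:main}, it has an expansion in $1/N$, whose coefficients are the limits of those for the scheme. It is therefore enough to prove the bound $\cO(N^{1-p})$ for the scheme with $n$ \emph{fixed}. This case is regular, and we treat it with Tanaka's representation \cite{Ta} and difference operators, in the spirit of \cite{Du}. In this proof only, constants depend on $n$.

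Let $\omega_i$ consist of $X^i_0$ and the $n$ increments of $B^i$, and let $\nu^N\coloneqq\frac1N\sum_i\delta_{\omega_i}$. For $\omega=(\omega^0,\ldots,\omega^n)$ and a signed measure $\nu$, define $x_0(\omega,\nu)\coloneqq\omega^0$ and
\[
x_{j+1}(\omega,\nu)\coloneqq x_j(\omega,\nu)+h\int K_\ell\big(x_j(\omega,\nu)-x_j(\omega',\nu)\big)\nu(\mathrm d\omega')-\frac hNK_\ell(0)+\omega^{j+1}.
\]
Then $X^{N,n,i}_T=x_n(\omega_i,\nu^N)$. The kernel $K_\ell$ has bounded derivatives of all orders. By induction on $j$, the derivatives of all orders $\ge1$ of $\nu\mapsto x_j(\omega,\nu)$, for the total variation norm, are bounded on bounded sets, uniformly in $\omega$ and $N$.

Let $\xi_r\coloneqq\phi_r(X^{N,n,i_r}_T)$, and let $E_l$ now denote integration in $\omega_l$. Changing $\omega_l$ moves $\nu^N$ by at most $2/N$. Hence, for every set $S$ of indices,
\begin{equation}\label{eq:diff}
\Big|\prod_{l\in S}(I-E_l)\,\xi_r\Big|\le C_{|S|}N^{-|S\setminus\{i_r\}|}.
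\end{equation}
The Hoeffding component $(\xi_r)_S$ satisfies the same bound. So the sum of the components with $|S|\le R$ is bounded. By orthogonality, the squared $L^2$ norm of the sum of the other components is at most
\[
\sum_{|S|=R+1}\E\Big|\prod_{l\in S}(I-E_l)\,\xi_r\Big|^2\le CN^{-R}.
\]
Taking $R=2k$, we may discard them.

It remains to sum the cumulants of $(\xi_1)_{S_1},\ldots,(\xi_k)_{S_k}$ over sets of size at most $R$. By independence, such a cumulant vanishes unless the sets $S'_r\coloneqq S_r\cup\{i_r\}$ form a connected hypergraph. In that case, with $e\coloneqq\sum_r(|S'_r|-1)$, their union has at most $e+1$ elements, of which $p$ are prescribed. For each $e$ there are thus $\cO(N^{e+1-p})$ terms, and each is $\cO(N^{-e})$ by \eqref{eq:diff}. \qed

\section{Proofs of auxiliary results in Section~\ref{sec:calc}}\label{sec:aux}

\begin{proof}[Proof of Lemma~\ref{lem:kernel}]
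For $a<d$ and a standard Gaussian vector $\xi$, we have $\E|x+r\xi|^{-a}\le C\max(|x|,r)^{-a}$. This gives the first bounds in \eqref{eq:heatw} and \eqref{eq:Kbound}. The second bound in \eqref{eq:heatw} is clear for $u\le h$. For $u>h$, we use $w_\ell^2\le1+1/u$ outside the ball of radius $\sqrt u$. On this ball, the integral of $w_\ell^2$ is at most $Cu^{d/2}+Cu^{(d-2)/2}L$, and $G_u\le Cu^{-d/2}$. The second bound in \eqref{eq:Kbound} holds because $w_0\in L^{3/2}+L^\infty$.

For \eqref{eq:Kholder}, let $s\coloneqq\min(1,|x|,|y|)$. If $|x-y|\ge s/2$, then $|K(x)-K(y)|\le2\kappa/s$. Otherwise $|K(x)-K(y)|\le C|x-y|s^{-2}$ by the mean value theorem. In both cases $|K(x)-K(y)|\le C|x-y|^{1/2}s^{-3/2}$, which is the claim for $r=r'=0$. In general, apply it to $x+r\xi$ and $y+r'\xi$ and take expectations. We conclude with the inequality $(1+|z|)^{1/2}G_1(z)\le CG_2(z)$ and \eqref{eq:heatw}.
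\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:mf}]
\emph{Step 1: a Gaussian bound.} Let $Y$ be an It\^o process with unit diffusion matrix and a drift bounded by a constant. Let $s<t$ and let $\phi\ge0$ be smooth with compact support. For $r\in[s,t]$, set $g(r)\coloneqq\E[G_{2(t-r)}*\phi(Y_r)\,|\,\cF_s]$. Apply It\^o's formula to $r'\mapsto G_{r-r'}*G_{2(t-r)}*\phi(Y_{r'})$ on $[s,r]$. Since $G_u\le CG_{2u}$ and $|\nabla G_u|\le Cu^{-1/2}G_{2u}$, we get
\[
g(r)\le CG_{2(t-s)}*\phi(Y_s)+C\int_s^r(r-r')^{-1/2}g(r')\dd r' .
\]
By Gronwall's lemma, $g(t)\le CG_{2(t-s)}*\phi(Y_s)$. This is the conditional bound in the statement. With $s=0$, it also bounds the density of $Y_t$ by $C\|\rho_0\|_\infty$.

\emph{Step 2: the drift stays bounded.} Let $\Lambda\coloneqq\sup_t\|K*\rho_t\|_\infty$, which is finite by \eqref{eq:Kbound}. Suppose that the drift $V$ of $Y^n$ is bounded by $\Lambda+1$ on $[0,t_k)$, so that Step~1 applies on $[0,t_k]$. By It\^o's formula, for $t\le t_k$,
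\[
\rho^n_t=G_t*\rho_0-\int_0^t\nabla G_{t-s}*\big(\rho^n_s\,K*\rho^n_s+g_s\big)\dd s,
\]
where $g_s(x)\coloneqq\rho^n_s(x)\,\E[V_s-K*\rho^n_s(Y^n_s)\,|\,Y^n_s=x]$. We have $\|g_s\|_\infty\le C$. If $\bar Y^n$ is an independent copy of $Y^n$, then \eqref{eq:Kholder}, H\"older's inequality and the local integrability of $w_0^{7/4}$ give
\[
\|g_s\|_{L^1}\le\E\big|K_\ell(Y^n_{\tau_s}-\bar Y^n_{\tau_s})-K(Y^n_s-\bar Y^n_s)\big|\le C\ell^{1/2}.
\]
So $\|g_s\|_{L^3}\le C\ell^{1/6}$. The density $\rho$ satisfies the same equation with $g=0$. By \eqref{eq:Kbound}, the function $e(t)\coloneqq\|\rho^n_t-\rho_t\|_{L^1}+\|\rho^n_t-\rho_t\|_{L^3}$ satisfies
\[
e(t)\le C\int_0^t(t-s)^{-1/2}\big(e(s)+\ell^{1/6}\big)\dd s .
\]
Hence $e\le C\ell^{1/6}$ on $[0,t_k]$, with $C$ independent of $k$. It follows that
\[
\|K_\ell*\rho^n_{t_k}\|_\infty\le\|K*\rho^n_{t_k}\|_\infty\le\Lambda+C\ell^{1/6}\le\Lambda+1
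\]
when $n$ is large. By induction on $k$, all the bounds hold on $[0,T]$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:occ}]
Part (1) follows from the boundedness of $\rho^n$.

For (2), let $s<t$. If $t-s\le2h$, then $\omega_t\le\ell^{-1/2}\omega_t^{1/2}\le C(t-s)^{-1/4}\omega_t^{1/2}$. If $t-s>2h$, then $u\coloneqq\tau_t-\tau_s\ge(t-s)/2$. By Lemma~\ref{lem:mf} and \eqref{eq:heatw},
\[
\E[\omega_t\,|\,\cF_{\tau_s}]\le Cw_{\sqrt u}(z_t-Y^n_{\tau_s})\le C(t-s)^{-1/4}w_0(z_t-Y^n_{\tau_s})^{1/2}.
\]
In both cases we conclude with $ab^{1/2}\le a^{3/2}+b^{3/2}$ and the boundedness of $\rho^n$.

For (3), we use $\omega_t^2\le1/h$ when $t\le s+2h$. For larger $t$, we use Lemma~\ref{lem:mf} and \eqref{eq:heatw}. This gives
\[
\E\Big[\int_s^T\omega_t^2\dd t\,\Big|\,\cF_s\Big]\le2+C\int_s^T\Big(1+\frac L{t-s+h}\Big)\dd t\le CL^2 .
\]
By successive conditioning, as in Khasminskii's lemma, $\E[(\int_0^T\omega_t^2\dd t)^p]\le p!\,(CL^2)^p$ for every integer $p$. The proof with $Y^n_t$ is the same.
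\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:ops}]
(1) Apply $E_l$ to \eqref{eq:repr}. Since $E_l\psi=0$, uniqueness of the representation gives $E_lZ^i=0$ for $i\ne l$. With \eqref{eq:Gamma}, this shows that $E_l\psi^i=0$ for every $l\le j+1$ other than $i$. Hence $\sA\psi$ and $\sR\psi$ are canonical. The norm bounds follow from the Cauchy-Schwarz inequality in time, \eqref{eq:repr}, \eqref{eq:Gamma} and Lemma~\ref{lem:occ}(3).

(2) We start with a smoothing inequality. Let $\omega(x,y)\coloneqq w_\ell(y_{\tau_t}-x_{\tau_t})$ and $a\coloneqq2q/(q+2)<2$. For $\varphi\in L^2(Q)$, H\"older's inequality in $y$ gives
\[
\int\omega|\varphi|\dd Q\le\Big(\int\omega^a|\varphi|^2\dd Q\Big)^{1/q}\Big(\int|\varphi|^2\dd Q\Big)^{1/2-1/q}\Big(\int\omega^a\dd Q\Big)^{1/2}.
\]
Raise this to the power $q$, integrate in $x$, and use Lemma~\ref{lem:occ}(1) twice. We obtain
\begin{equation}\label{eq:smooth}
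\Big\|\int|\Gamma_t(y,\cdot)||\varphi(y)|\,Q(\mathrm dy)\Big\|_q\le C\|\varphi\|_2 .
\end{equation}

We have $\sA\psi=\int_0^Tg_t\dd t$, where $g\coloneqq\sum_ig^i$ is adapted and
\[
g^i_t(x)\coloneqq\int Z^i_t(x^1,\ldots,x^{i-1},y,x^{i+1},\ldots,x^j)\cdot\Gamma_t(y,x^i)\,Q(\mathrm dy).
\]
Let $\mathcal I$ be an interval of length $\delta$, and freeze the variables other than the $i$-th one. By \eqref{eq:smooth} and the Cauchy-Schwarz inequality in time, the $L^q(Q)$ norm of $\int_{\mathcal I}|g^i_t|\dd t$ is at most $C\sqrt\delta$ times the $L^2(Q)$ norm of $(\int_{\mathcal I}|Z^i_t|^2\dd t)^{1/2}$. The latter is at most the $L^q(Q)$ norm of the same function. Integrating the other variables, we get
\begin{equation}\label{eq:Aloc}
\Big\|\int_{\mathcal I}|g_t|\dd t\Big\|_q\le C\sqrt\delta\,\Big\|\Big(\int_{\mathcal I}|Z_t|^2\dd t\Big)^{1/2}\Big\|_q .
\end{equation}

Cut $[0,T]$ into consecutive intervals $\mathcal I_1,\ldots,\mathcal I_J$ of length $\delta$. Set
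\[
\alpha_r(\psi)\coloneqq\Big\|\Big(\int_{\mathcal I_r}|Z_t|^2\dd t\Big)^{1/2}\Big\|_q,\qquad[\psi]\coloneqq\sum_{r=1}^J2^r\alpha_r(\psi).
\]
Let $s$ be the left endpoint of $\mathcal I_r$. Since $\int_0^sg_t\dd t$ is $\cF_s$-measurable, $\sA\psi$ and $\int_s^Tg_t\dd t$ have the same integrand on $\mathcal I_r$ in the representation \eqref{eq:repr}. By \eqref{eq:repr} and \eqref{eq:Aloc},
\[
\alpha_r(\sA\psi)\le C\sqrt\delta\sum_{r'\ge r}\alpha_{r'}(\psi),
\]
with $C$ independent of $\delta$. Hence $[\sA\psi]\le2C\sqrt\delta\,[\psi]\le\frac12[\psi]$ for a small $\delta$, which does not depend on $n$. Moreover $[\psi]\le C\|\psi\|_q$ by \eqref{eq:repr}, and $\|\sA\psi\|_q\le C[\psi]$ by \eqref{eq:Aloc}. So $\|\sA^k\psi\|_q\le C2^{-k}\|\psi\|_q$, and the Neumann series converges in every $L^q$.
\end{proof}

\section{Proof of Theorem~\ref{thm:dom}}\label{sec:dom}

We use the moment form of Talagrand's inequality \cite[Proposition 3.1]{GLZ}. If $\xi_1,\ldots,\xi_N$ are independent centered variables in a separable Hilbert space and $p\ge1$, then
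\begin{equation}\label{eq:tal}
\Big\|\sum_l\xi_l\Big\|_{L^p}\le C\Big(\E\Big|\sum_l\xi_l\Big|+\sqrt p\,\Sigma+p\,\big\|\max_l|\xi_l|\big\|_{L^p}\Big),\qquad\Sigma^2\coloneqq\sup_{|\varphi|\le1}\sum_l\E\langle\xi_l,\varphi\rangle^2,
\end{equation}
where $C$ is universal.

\emph{Step 1: tail of the cost on a short interval.} Let $\mathcal I\subset[0,T]$ be an interval of length $\delta$, and let $S_{\mathcal I}$ be the increment of $S$ on $\mathcal I$. Under $Q^{\otimes N}$ and conditionally on $X^i$, the variables $\xi_l\coloneqq\Gamma_\cdot(X^i,X^l)$, $l\ne i$, are i.i.d. and centered in $L^2(\mathcal I;\R^d)$. The three parts of Lemma~\ref{lem:occ} give, in this order and uniformly in $X^i$,
\[
\E\Big|\sum_l\xi_l\Big|\le C\sqrt{NL},\qquad\Sigma^2\le CN\delta^{3/4},\qquad\big\|\max_l|\xi_l|\big\|_{L^p}\le CN^{1/p}\sqrt p\,L .
\]
For the second one, we used Schur's test for the kernel $|t-s|^{-1/4}$ on $\mathcal I\times\mathcal I$. Let $p\ge\log N$, so that $N^{1/p}\le e$. Apply \eqref{eq:tal} with exponent $2p$, square, and sum over $i$. As $v$ is bounded and $L\le\beta\log N$, we find
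\[
\|S_{\mathcal I}\|_p\le C_1\Big(\beta\log N+p\,\delta^{3/4}+\frac{p^3L^2}N\Big),
\]
where $C_1$ depends neither on $p$ nor on $\delta$. Thus the logarithmic divergence affects the typical size of $S_{\mathcal I}$, but not the rate of decay of its tail.

Fix an integer $J$ such that $\delta\coloneqq T/J$ satisfies $4C_1\delta^{3/4}\le1/(3e)$. Let $u=b\log N$, with a fixed $b\ge b_0\coloneqq\max(2,3eC_1\beta)$, and let $p=4u$. For $N$ large enough, $\|S_{\mathcal I}\|_p\le u/e$. By Markov's inequality,
\begin{equation}\label{eq:tail}
Q^{\otimes N}(S_{\mathcal I}\ge u)\le e^{-4u}.
\end{equation}

\emph{Step 2: change of measure.} For $u>0$, let $\sigma(u)\coloneqq\inf\{t:S_t\ge u\}\wedge T$. Since $S_{\sigma(u)}\le u$, the usual estimate for exponential martingales gives
\begin{equation}\label{eq:expmart}
\|\cE_{\sigma(u)}\|_p\le e^{(p-1)u/2}\qquad\text{for all }p\ge1 .
\end{equation}
Let $u_0\coloneqq\max(M,b_0)\log N$ and $u_j\coloneqq2^ju_0$. For $1\le j\le J$, consider the event
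\[
\mathcal A_j\coloneqq\{S_{(j-1)\delta}<u_{j-1},\ S_{j\delta}\ge u_j\}.
\]
It belongs to $\cF_{\sigma(u_j)}$, since $S_{t\wedge\sigma(u_j)}=S_t\wedge u_j$. On $\mathcal A_j$, the increment of $S$ on $[(j-1)\delta,j\delta]$ is at least $u_{j-1}$. By the Cauchy-Schwarz inequality, \eqref{eq:expmart} and \eqref{eq:tail},
\[
P(\mathcal A_j)\le e^{u_j/2}\,Q^{\otimes N}(\mathcal A_j)^{1/2}\le e^{u_{j-1}}e^{-2u_{j-1}}\le N^{-M}.
\]
Set $\sigma\coloneqq\sigma(u_J)$. Since $S_0=0$, the event $\{\sigma<T\}\subset\{S_T\ge u_J\}$ is contained in the union of the $\mathcal A_j$. Hence $P(\sigma<T)\le JN^{-M}$. The measures $P$ and $P^*$ coincide on $\cF_\sigma$, so $P^*(\sigma<T)=P(\sigma<T)$.

Finally, let $p\coloneqq1+2\log N/u_J$. This number lies in $(1,2]$ and does not depend on $N$. By \eqref{eq:expmart}, $\|\cE_\sigma\|_p\le N$. H\"older's inequality then gives \eqref{eq:dom}, with $q$ the conjugate exponent of $p$. The densities of $P$ and $P^*$ agree on $\{\sigma=T\}$, which gives \eqref{eq:dom2}. \qed

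\end{document}
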